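\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\NS{\operatorname{NS}}
\def\Div{\operatorname{div}}
\def\ord{\operatorname{ord}}
\def\mult{\operatorname{mult}}
\def\Supp{\operatorname{Supp}}
\def\reg{\mathrm{reg}}
\def\rddelta{\lfloor\Delta\rfloor}

\begin{document}
\title[Indices and Iitaka fibrations of K\"ahler varieties]{The index conjecture and effective Iitaka fibrations for compact K\"ahler varieties}
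\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $(X,\Delta)$ is a compact K\"ahler slc pair with $K_X+\Delta\equiv 0$, then $m(K_X+\Delta)\sim 0$ for an integer $m$ depending only on the dimension and on a rational DCC set containing the coefficients of $\Delta$. We also prove the effective Iitaka fibration conjecture for compact K\"ahler lc pairs. In particular, in each dimension one pluricanonical system defines the Iitaka fibration of every non-uniruled compact K\"ahler manifold. The pluricanonical representation of a K\"ahler variety can be infinite. We bound it uniformly on the bimeromorphic maps of a Calabi--Yau pair which fix a big class modulo divisor classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of compact K\"ahler surfaces is effective. If $K_X\equiv0$, then $12K_X\sim 0$, and one fixed multiple of $K_X$ defines the Iitaka fibration of every surface of nonnegative Kodaira dimension. In higher dimensions these statements become the \emph{index conjecture} and the \emph{effective Iitaka fibration conjecture}. They are the quantitative counterparts of abundance.

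For compact K\"ahler lc pairs, abundance is due to Campana--H\"oring--Peternell and O.~Das--Ou in dimension three \cite{CHP16,DO24,DO25}. It has recently been obtained in all dimensions, along with good minimal models \cite{HX26,OAI26a,HL26}. For non-normal threefolds S.~Das proved the following K\"ahler version of Fujino's theorem \cite{Fuj00}.

\begin{theorem}\cite[Theorem 1.3]{Das26a}
On a compact K\"ahler slc threefold $(X,\Delta)$, nefness of $K_X+\Delta$ implies semiampleness.
\end{theorem}

In particular a numerically trivial $K_X+\Delta$ is torsion, although no bound for its order is given. Das also showed that even this fails in Fujiki's class $\mathcal C$. For projective varieties both conjectures were settled recently, after work of Fujino--Mori \cite{FM00}, Birkar--Zhang \cite{BZ16}, Jiang--Liu \cite{JL21} and many others (see also \cite{UI26}).

\begin{theorem}\cite{OAI26b,OAI26c}
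The index of a projective slc pair with $K_X+\Delta\sim_\Q0$ is bounded in terms of its dimension and a finite set containing its coefficients. In each dimension, one pluricanonical system defines the Iitaka fibration of every smooth projective variety of nonnegative Kodaira dimension.
\end{theorem}

The purpose of this article is to prove both conjectures in the K\"ahler category. Throughout, $\Phi\subset[0,1]\cap\Q$ is a set satisfying the descending chain condition (DCC).

\begin{theorem}\label{thm:index}
There is a positive integer $m=m(n,\Phi)$ with the following property. If $(X,\Delta)$ is a compact K\"ahler slc pair of dimension $n$ with coefficients in $\Phi$ and $K_X+\Delta\equiv0$, then $m(K_X+\Delta)$ is Cartier and $\mathcal O_X(m(K_X+\Delta))\cong\mathcal O_X$.
\end{theorem}

The integer $m$ does not depend on the number of components of $X$. The proof is given in Section \ref{sec:index}.

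\begin{theorem}\label{thm:iitaka}
There is a positive integer $l=l(n,\Phi)$ with the following property. If $(X,\Delta)$ is a compact K\"ahler lc pair of dimension $n$ with coefficients in $\Phi$ and $K_X+\Delta$ is pseudoeffective, then $|\lfloor l(K_X+\Delta)\rfloor|$ is nonempty and defines a map bimeromorphic to the Iitaka fibration of $K_X+\Delta$.
\end{theorem}

As an application we obtain the following. Its first part extends Enriques' criterion $P_{12}=0$ to compact K\"ahler manifolds of any dimension.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item There is $l=l(n)$ such that a compact K\"ahler manifold $X$ of dimension $n$ is uniruled if and only if $H^0(X,lK_X)=0$.
\item The Iitaka volumes of the pairs in Theorem \ref{thm:iitaka} form a DCC set.
\end{enumerate}
\end{corollary}

\noindent\textbf{The projective strategy and our idea:}
In the projective case, the passage from normal to slc pairs rests on a bound for the scalar by which a $B$-birational self-map of a klt Calabi--Yau pair acts on its pluricanonical form \cite{OAI26c}. No such bound exists for K\"ahler varieties. Already on a non-algebraic K3 surface the scalar need not be a root of unity \cite{McM02}.

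Das observed that on a surface the scalar is a root of unity if the map fixes a $(1,1)$-class of positive square modulo $\NS_\R$, and that this condition survives the passage across a $\mathbb P^1$-fibration \cite[Lemmas 7.2 and 7.3]{Das26a}. We adopt his condition. His proof of finiteness uses the Hodge index theorem on a surface. We replace it by the following uniform statement in all dimensions. Put $T(X)=H^2(\widetilde X,\Q)/\NS(\widetilde X)_\Q$ for a resolution $\widetilde X$, and call the image of a big class in $T(X)_\R$ \emph{positive}.

\begin{theorem}\label{thm:char}
There is a positive integer $N=N(n,m)$ with the following property. Let $(X,\Delta)$ be a compact K\"ahler lc pair of dimension $n$ with $m(K_X+\Delta)\sim0$. If a $B$-bimeromorphic self-map $g$ of $(X,\Delta)$ fixes a positive class in $T(X)_\R$, then $g^N$ acts trivially on $H^0(X,m(K_X+\Delta))$.
\end{theorem}

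For klt pairs we pass to a cover which splits into projective varieties, symplectic varieties and a torus. On a non-projective symplectic factor the condition forces $g$ to fix the symplectic form. On the torus it forces all Galois conjugates of the determinant of $g$ to have modulus one, even though $g$ may have infinite order and the torus is not polarized. The projective factors are covered by \cite{OAI26c}.

To use this bound we follow the residue calculus of Fujino and Koll\'ar \cite{Fuj00}, \cite[Chapter 4]{Kol13}, and carry a positive class along with the residue. Three numbers then become orders of scalars as in Theorem \ref{thm:char}: the index of an lc pair, the order of the gluing obstruction of an slc pair, and the denominators in the canonical bundle formula. The first two give Theorem \ref{thm:index}. The third gives Theorem \ref{thm:iitaka} by the method of \cite{FM00,BZ16}.

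The proofs use three results from recent preprints, which are stated as Theorems \ref{thm:mmp}, \ref{thm:BB} and \ref{thm:proj}. Our constants are not explicit.

Section \ref{sec:prelim} contains definitions and quoted results. Section \ref{sec:klt} proves Theorem \ref{thm:char} for klt pairs, and Section \ref{sec:links} extends it to lc pairs and to degenerations. Theorem \ref{thm:index} is proved in Section \ref{sec:index}, and Theorem \ref{thm:iitaka} and Corollary \ref{cor:main} in Section \ref{sec:iitaka}.

\section{Preliminaries}\label{sec:prelim}

A variety is an irreducible reduced complex space, and boundaries are effective $\Q$-divisors. For singularities of pairs, including slc pairs, we follow \cite{Kol13,Fuj22a,Das26a}. We write $\mathcal O_X(m(K_X+\Delta))$ for the divisorial sheaf $\omega_X^{[m]}(m\Delta)$. The notation $K_X+\Delta\equiv0$ means that the real first Chern class vanishes on a resolution of each component of $X$. Subvarieties, finite covers and projective modifications of compact K\"ahler varieties are K\"ahler.

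\begin{definition}
An \emph{$m$-form} on a normal variety $V$ is a nonzero meromorphic section $\theta$ of $\omega_V^{[m]}$. For a prime divisor $E$ over $V$ put $a(E,\theta)=1+\frac1m\ord_E\theta$. We say that $\theta$ \emph{trivializes} $(V,\Delta)$ on an open set $U$ if $\Div\theta=-m\Delta$ on $U$. We omit $U$ when $U=V$.
\end{definition}

In this situation $a(E,\theta)$ is the log discrepancy $a(E,V,\Delta)$ whenever the centre of $E$ meets $U$. The pair is klt on $U$ if and only if the measure $|\theta|^{2/m}$ is locally finite there. A bimeromorphic map between compact pairs trivialized by $m$-forms is $B$-bimeromorphic if and only if it pulls one form back to a constant multiple of the other.

Let $(V,\Delta)$ be dlt. We count $V$ itself as an lc centre. The other lc centres are the irreducible components of intersections of components of $\rddelta$. Each lc centre $W$ is normal, and the pair is log smooth at its general point. Adjunction gives a dlt pair $(W,\Delta_W)$, whose lc centres are those of $(V,\Delta)$ contained in $W$. It is klt exactly when $W$ is minimal. See \cite[Theorems 4.16 and 4.19]{Kol13}, and \cite{Fuj22a} for the analytic setting. If $m$ is even and $\theta$ trivializes $(V,\Delta)$ on an open set $U$ meeting $W$, then the iterated residue $\theta_W$ does not depend on the order of the divisors. It is an $m$-form which trivializes $(W,\Delta_W)$ on $U\cap W$.

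\begin{definition}
For a compact K\"ahler variety $V$ with a K\"ahler resolution $\widetilde V$, let $\NS(\widetilde V)_\Q$ be the space of rational $(1,1)$-classes and put
\[T(V)=H^2(\widetilde V,\Q)/\NS(\widetilde V)_\Q.\]
A class $\tau\in T(V)_\R$ is \emph{positive} if it is the image of a big $(1,1)$-class on $\widetilde V$.
\end{definition}

A modification of compact K\"ahler manifolds changes $H^2$ only by classes of exceptional divisors. Pullback and pushforward along it preserve bigness. Hence the rational Hodge structure $T(V)$ and the notion of positivity are bimeromorphic invariants.

Let $h\colon W\dashrightarrow V$ be a meromorphic map whose image meets $V_{\reg}$. We lift it to a resolution of $V$ which is an isomorphism over $V_{\reg}$, resolve the lift, and obtain $h^*\colon T(V)\to T(W)$. We have $(k\circ h)^*=h^*k^*$ if $k$ is holomorphic at a general point of $h(W)$ and sends it to a smooth point, since $k$ can be resolved without modifying that point. In particular, for an lc centre $W$ of a dlt pair $(V,\Delta)$ there is a restriction $\tau\mapsto\tau|_W$, and these restrictions are transitive.

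\begin{lemma}\label{lem:T}
Let $V$ be a compact K\"ahler variety.
\begin{enumerate}
\item $T(V)$ has no nonzero rational class of type $(1,1)$.
\item If $0\in T(V)_\R$ is positive, then $V$ is Moishezon.
\item A positive class is represented by a K\"ahler class on some smooth model of $V$, and on every smooth projective modification of that model.
\item If $h\colon V'\to V$ is surjective and generically finite, then $h^*$ preserves positivity. If the resolutions of $V$ and $V'$ have the same $h^{2,0}$, then $h^*\colon T(V)\to T(V')$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), any rational lift of such a class has type $(1,1)$. For (2), bigness is an open condition, so a big class in $\NS_\R$ yields a big line bundle. For (3), on a suitable modification a big class is the sum of a K\"ahler class and the class of an $\R$-divisor \cite{DP04}. On a further projective modification we add a small relatively ample class.

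In (4) we may assume that $V$ and $V'$ are smooth. Pullback preserves bigness, and $H^2(V',\Q)=h^*H^2(V,\Q)\oplus\ker h_*$ as Hodge structures. If the numbers $h^{2,0}$ agree, then $\ker h_*$ has type $(1,1)$.
\end{proof}

We use dlt modifications, small $\Q$-factorializations and terminal models of compact K\"ahler pairs without further comment; see \cite{Fuj22a,DHP24} and \cite[Section 2]{HX26}. The next theorem builds on \cite{HX26}. In \cite{HL26} it is deduced from the existence of good Zariski decompositions, which is \cite[Theorem 2.13]{OAI26a}. The latter uses the logarithmic Iitaka subadditivity theorem from the same series of preprints.

\begin{theorem}\cite[Theorem 1.1 and Corollary 1.2]{HL26}\label{thm:mmp}
Let $(X,\Delta)$ be a compact K\"ahler lc pair. There is a bimeromorphic map $X\dashrightarrow Y$ to a compact K\"ahler $\Q$-factorial dlt pair $(Y,\Delta_Y)$, where $\Delta_Y$ is the strict transform of $\Delta$ plus the extracted divisors, with the following properties. On a common resolution
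\[p^*(K_X+\Delta)=q^*(K_Y+\Delta_Y)+F,\qquad F\geq0,\quad q_*F=0.\]
If $K_X+\Delta$ is pseudoeffective, then $K_Y+\Delta_Y$ is semiample. Otherwise there is a projective contraction $Y\to Z$ of a $(K_Y+\Delta_Y)$-negative extremal ray with $\dim Z<\dim Y$. If $(X,\Delta)$ is dlt, no divisor need be extracted. If $K_X+\Delta$ is nef, then it is semiample.
\end{theorem}

The following extends the decomposition theorem of \cite{BGL22} to pairs.

\begin{theorem}\cite{MWWZ}\label{thm:BB}
Let $(W,B)$ be a compact K\"ahler klt pair with $K_W+B\sim_\Q0$. Then some finite quasi-\'etale cover of $(W,B)$ is the product of a rationally connected pair $(F,B_F)$, a complex torus, strict Calabi--Yau varieties and irreducible holomorphic symplectic varieties.
\end{theorem}

The last two kinds of factors have canonical singularities and trivial canonical bundle. On every quasi-\'etale cover of such a factor, the algebra of reflexive forms is generated by the volume form in the first case and by the symplectic form in the second. We regard factors of these kinds in dimension two as symplectic. Reflexive forms on klt spaces extend to resolutions \cite{KS21}.

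\begin{theorem}[{The character theorem of \cite{OAI26c}; see \S1.2 there}]\label{thm:proj}
There is a positive integer $N_0=N_0(n,m)$ with the following property. If an $m$-form $\theta$ trivializes a projective klt pair $(V,B)$ of dimension at most $n$, and $g$ is a birational self-map of $V$ with $g^*\theta=\lambda\theta$, $\lambda\in\C^*$, then $\lambda^{N_0}=1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{BZ16}, \cite[Theorem 1.3]{Bir21}}]\label{thm:BZ}
Fix $d$, $r$ and a DCC set $\Lambda\subset[0,1]$. Consider projective log smooth pairs $(Z,B)$ of dimension $d$ with coefficients in $\Lambda$, and nef $\Q$-divisors $M$ such that $rM$ is Cartier and $K_Z+B+M$ is big. There is $l_0=l_0(d,r,\Lambda)$ such that $|\lfloor l(K_Z+B+M)\rfloor|$ is birational for every positive multiple $l$ of $l_0$. The volumes of the divisors $K_Z+B+M$ form a DCC set.
\end{theorem}

\section{Boundedness of Pluricanonical Representation}\label{sec:klt}

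In this section we prove Theorem \ref{thm:char} for klt pairs. We begin with the two kinds of factors which can be non-projective.

\begin{lemma}\label{lem:symplectic}
Let $Y$ be a compact K\"ahler variety which is not Moishezon. Assume that the holomorphic $2$-forms on a resolution are the multiples of one form $\sigma$. If a bimeromorphic self-map $g$ fixes a positive class, then $g^*\sigma=\sigma$.
\end{lemma}

\begin{proof}
The fixed class is nonzero by Lemma \ref{lem:T}(2). Thus the kernel of $g^*-1$ on $T(Y)$ is a nonzero rational Hodge substructure. By Lemma \ref{lem:T}(1) it has a nonzero $(2,0)$-part, which must be $\C\sigma$.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $A$ be a complex torus of dimension $q$, and let $g$ be an automorphism of the Hodge structure $H=H^1(A,\Q)$ which maps some lattice onto itself. Assume that $g\alpha-\alpha\in\NS(A)_\R$ for a K\"ahler class $\alpha\in\bigwedge^2H_\R$. Then $\delta=\det(g|_{H^{1,0}})$ is a root of unity of degree at most $\binom{2q}{q}$ over $\Q$.
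\end{lemma}

\begin{proof}
The eigenvalues of $g$ are algebraic integers and $\det g=\pm1$. The number $\delta$ is an eigenvalue on $\bigwedge^qH$, which gives the bound for its degree. By Kronecker's theorem it suffices to show that all conjugates of $\delta$ have modulus one.

The semisimple part of $g$ lies in $\Q[g]$, so it is a Hodge automorphism. It acts on $T(A)$ as the semisimple part of the action of $g$, so it also fixes the image of $\alpha$. We may therefore assume that $g$ is semisimple. Let $H_\mu\subset H_\C$ be the eigenspaces, and put $h_\mu=\dim H_\mu$ and $p_\mu=\dim H_\mu^{1,0}$.

The space $\NS(A)_\C$ is stable under $\bigwedge^2u$ for every $u\in\Q[g]$, and hence for every $u\in\C[g]$ by Zariski density. Such a $u$ acts on the spaces $H_\mu$ by arbitrary scalars. It follows that $\NS(A)_\C$ is the direct sum of its intersections with the spaces $H_\mu\wedge H_\nu$, indexed by unordered pairs $\{\mu,\nu\}$.

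Fix an eigenvalue with $|\mu|\neq1$, and let $\beta$ be the component of $\alpha$ in $H_\mu\wedge H_{\bar\mu}$. The corresponding component of $g\alpha-\alpha$ is $(|\mu|^2-1)\beta$, so $\beta\in\NS(A)_\C$. In a basis of eigenvectors of $H^{1,0}$, the class $\alpha$ is a positive definite Hermitian matrix, and $\beta$ consists of its diagonal blocks for $\mu$ and $\bar\mu$. Therefore $\beta$ is a nondegenerate element of $\bigwedge^2(H_\mu+H_{\bar\mu})$.

Let $\rho$ be a field automorphism of $\C$, acting on $H\otimes_\Q\C$ through the second factor. Then $\rho(\beta)\in H_{\rho(\mu)}\wedge H_{\rho(\bar\mu)}$ is nondegenerate. It lies in $\NS(A)_\C$, so it has type $(1,1)$. Hence it is a perfect pairing between the duals of $H^{1,0}_{\rho(\mu)}$ and $H^{0,1}_{\rho(\bar\mu)}$. This gives
\begin{equation}\label{eq:balance}
p_{\rho(\mu)}+p_{\rho(\bar\mu)}=h_\mu\qquad\text{whenever }|\mu|\neq1,
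\end{equation}
including the case where $\mu$ is real.

Since $\rho$ permutes the eigenvalues, $\delta=\prod_\mu\rho(\mu)^{p_{\rho(\mu)}}$. The eigenvalues of modulus one do not affect the following products, so \eqref{eq:balance} yields
\[|\rho^{-1}(\delta)|^2=\prod_\mu|\mu|^{p_{\rho(\mu)}+p_{\rho(\bar\mu)}}=\prod_\mu|\mu|^{h_\mu}=|\det g|=1.\qedhere\]
\end{proof}

\begin{theorem}\label{thm:klt}
There is a positive integer $N=N(n,m)$ with the following property. Let $\theta$ be an $m$-form trivializing a compact K\"ahler klt pair $(W,B)$ of dimension at most $n$. Let $g$ be a bimeromorphic self-map with $g^*\theta=\lambda\theta$, $\lambda\in\C^*$, which fixes a positive class $\tau\in T(W)_\R$. Then $\lambda^N=1$.
\end{theorem}

\begin{proof}
\textbf{Step 1:} \emph{We lift $g$ to a cover.}
Replace $(W,B)$ by a terminal model. The prime divisors on $W$ are then exactly the divisors $E$ over $W$ with $a(E,\theta)\leq1$. Hence $g$ is an isomorphism in codimension one, and it induces an outer automorphism of the finitely generated group $\pi_1(W_{\reg})$.

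Choose a cover $W'\to W$ as in Theorem \ref{thm:BB} with $\dim F$ as small as possible. Every quasi-\'etale cover $F_1$ of $F$ is then rationally connected. Indeed, if we apply Theorem \ref{thm:BB} to $F_1$, minimality leaves no room for any other factor. Write
\[W'=P\times A\times Y_1\times\dots\times Y_s.\]
Here $A$ is the torus, $Y_j$ is symplectic of dimension $2n_j$ with form $\sigma_j$, and $P$ is the product of $F$ and the strict Calabi--Yau factors. A resolution of $P$ has no holomorphic $2$-forms, so $P$ is Moishezon. It is K\"ahler with rational singularities, hence projective \cite{Nam02}.

Intersect all subgroups of $\pi_1(W_{\reg})$ of index $\deg(W'/W)$. The result is a characteristic subgroup of finite index. It defines a quasi-\'etale Galois cover $W''\to W$ which factors through $W'$. The map $g$ lifts to a bimeromorphic self-map of $W''$. We keep the notation $g$, $\theta$, $\tau$ on $W''$.

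\textbf{Step 2:} \emph{The action on forms.}
A subgroup of finite index in a product of groups contains a product of subgroups of finite index. So $W''$ is dominated by a product of quasi-\'etale covers of the factors of $W'$. Therefore, on a resolution of $W''$,
\begin{equation}\label{eq:forms}
H^{1,0}=H^{1,0}(A),\qquad H^{2,0}=H^{2,0}(A)\oplus\C\sigma_1\oplus\dots\oplus\C\sigma_s.
\end{equation}
Write $g^*\sigma_j=\sum_kc_{jk}\sigma_k+\eta_j$ with $\eta_j\in H^{2,0}(A)$. Comparing ranks at a general point gives
\[2n_j=\sum_{k:\,c_{jk}\neq0}2n_k+\operatorname{rank}\eta_j.\]
The matrix $(c_{jk})$ is invertible, because $g^*$ preserves $\bigwedge^2H^{1,0}$. Summing over $j$, we see that each of its columns has exactly one nonzero entry and that all $\eta_j$ vanish. After replacing $g$ by $g^{n!}$ we may assume that $g^*\sigma_j=c_j\sigma_j$ for all $j$.

Let $W''\to Y_j''\to Y_j$ be the Stein factorization. The second map is quasi-\'etale. The general fibres of the first are the closures of the leaves of $\ker\sigma_j$. So $g$ induces a bimeromorphic self-map $g_j$ of $Y_j''$, with $g_j^*\sigma_j=c_j\sigma_j$.

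\textbf{Step 3:} \emph{The torus and the symplectic factors.}
By \eqref{eq:forms}, Lemma \ref{lem:T}(4) and the K\"unneth formula,
\[T(W'')=T(W')=T(A)\oplus T(Y_1)\oplus\dots\oplus T(Y_s),\qquad T(Y_j)=T(Y_j'').\]
The first summand is the image of $\bigwedge^2H^1$, and the others are pulled back from the $Y_j''$. Hence $g^*$ preserves every summand and fixes every component of $\tau$.

Represent $\tau$ by a K\"ahler current on a product of resolutions of the factors of $W'$. Its restriction to almost every slice is a K\"ahler current, so every component of $\tau$ is positive. On $A$, averaging over translations shows that a big class is K\"ahler.

The map $g^*$ preserves the integral $H^1$ of a resolution of $W''$. Thus Lemma \ref{lem:torus} shows that $\delta=\det(g^*|_{H^{1,0}})$ is a root of unity of order bounded in terms of $n$. If $Y_j''$ is not Moishezon, then $c_j=1$ by Lemma \ref{lem:symplectic}. Otherwise $Y_j''$ is projective, and Theorem \ref{thm:proj} applied to $g_j$ gives $(c_j^{mn_j})^{N_0}=1$.

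\textbf{Step 4:} \emph{The projective factor.}
Put $R=A\times\prod Y_j$, and let $\Omega$ be the product of a volume form on $A$ and the forms $\sigma_j^{n_j}$. On $W''$ we have $g^*\Omega=\lambda_R\Omega$ with $\lambda_R=\delta\prod c_j^{n_j}$. By Step 3, the order of $\lambda_R^m$ is bounded in terms of $n$ and $m$. On $W'$ we can write $\theta=\theta_P\otimes\Omega^{\otimes m}$, where the $m$-form $\theta_P$ trivializes the klt pair induced on $P$.

The cover $W''\to W'$ is Galois, and it is \'etale over $P_{\reg}\times R_{\reg}$. Hence the connected components of the preimages of the slices $P_{\reg}\times\{y\}$, $y\in R_{\reg}$, are all isomorphic as covers of $P_{\reg}$. Let $P''\to P$ be the corresponding finite cover. It carries a projective klt pair trivialized by $\theta_P$.

These components are leaves of $\ker\Omega$. So $g$ maps a general one bimeromorphically to another one. Identifying both with open subsets of $P''$, we get a birational self-map of $P''$ which multiplies $\theta_P$ by $\lambda\lambda_R^{-m}$. Theorem \ref{thm:proj} gives $(\lambda\lambda_R^{-m})^{N_0}=1$. This bounds the order of $\lambda$ in terms of $n$ and $m$.
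\end{proof}

\section{Residues and Links of Minimal Centres}\label{sec:links}

In this section $m$ is even. The statements about residues in Lemma \ref{lem:compare} and Proposition \ref{prop:link} are analytic versions of \cite[Lemma 4.9]{Fuj00} and \cite[Theorem 4.40]{Kol13}; see also \cite{Das26b} for connectedness in the analytic setting. We give the proofs because we must also keep track of classes in $T$.

\begin{lemma}\label{lem:compare}
Let $\phi\colon V\dashrightarrow V'$ be a bimeromorphic map between compact K\"ahler dlt pairs $(V,\Delta)$ and $(V',\Delta')$. Let $U\subset V$ and $U'\subset V'$ be open sets with the same preimage in the graph of $\phi$. Assume that $m$-forms $\theta'$ and $\theta=\phi^*\theta'$ trivialize the pairs on $U'$ and $U$. Let $W\subset U$ be a minimal lc centre.
\begin{enumerate}
\item The restriction to $W$ of a positive class in $T(V)_\R$ is positive.
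\item There are a minimal lc centre $W'\subset U'$ and a bimeromorphic map $\psi\colon W\dashrightarrow W'$ such that $\psi^*\theta'_{W'}=\theta_W$ and $\psi^*(\tau|_{W'})=(\phi^*\tau)|_W$ for all $\tau\in T(V')_\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V^\sharp$ be a common K\"ahler log resolution which dominates resolutions of $V$ and $V'$ that are isomorphisms over the smooth loci. Choose a chain of lc centres $V=S_0\supset S_1\supset\dots\supset S_k=W$, each a divisor in the preceding one. Put $S_0^\sharp=V^\sharp$, and let $S^\sharp_{i+1}$ be the strict transform of $S_{i+1}$ under $S_i^\sharp\to S_i$. The residue along a divisor does not depend on the model. By induction, $S_i^\sharp$ is therefore a component of the intersection of $i$ divisors on $V^\sharp$ along which $\theta$ has poles of order $m$, and the residue of $\theta$ on $S_i^\sharp$ is $\theta_{S_i}$.

Put $W^\sharp=S_k^\sharp$. It is bimeromorphic to $W$, and the inclusion $W^\sharp\subset V^\sharp$ computes the restriction $T(V)\to T(W)$. By Lemma \ref{lem:T}(3) we can choose $V^\sharp$ so that a given positive class is represented by a K\"ahler class. This proves (1).

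The image $W'\subset U'$ of $W^\sharp$ is an lc centre. Near a general point of $W'$ choose coordinates $(x_1,\dots,x_e,y)$ with $W'=\{x=0\}$ and
\[\theta'=(\text{unit})\cdot(d\log x_1\wedge\dots\wedge d\log x_e\wedge dy)^{\otimes m}.\]
At a general point of $W^\sharp$ let $z_1,\dots,z_k$ be equations of the $k$ divisors above. Then $x_i=(\text{unit})\cdot\prod_jz_j^{a_{ij}}$, and the matrix $a=(a_{ij})$ does not depend on the point. The residue on $W^\sharp$ is nonzero, so $a$ has rank $k$.

Suppose that $e>k$. There are multiplicatively independent Laurent monomials $h_1,\dots,h_{e-k}$ in the $x_i$ which have order zero along every $\{z_j=0\}$. Up to a unit from $W'$, the residue on $W^\sharp$ is
\[(d\log h_1\wedge\dots\wedge d\log h_{e-k}\wedge dy)^{\otimes m}.\]
So $(h_1,\dots,h_{e-k})$ maps the compact general fibre of $W^\sharp\to W'$ dominantly to $(\mathbb P^1)^{e-k}$. Since $(\C^*)^{e-k}$ has infinite Haar measure, we get $\int_W|\theta_W|^{2/m}=\infty$. This is impossible, as $(W,\Delta_W)$ is klt.

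Thus $e=k$ and $W^\sharp\to W'$ is generically finite. After multiplying the $z_j$ by units, the map $V^\sharp\to V'$ has the form $(z,y)\mapsto(z^a,y)$ near a general point of $W^\sharp$. It is generically injective, so $|\det a|=1$. If two points of $W^\sharp$ lay over the same general point of $W'$, this local form would show that the images of disjoint neighbourhoods of them share an open set. Hence $W^\sharp\to W'$ is bimeromorphic.

As $m$ is even, this map pulls $\theta'_{W'}$ back to $\theta_W$. In particular $|\theta'_{W'}|^{2/m}$ is integrable, so $W'$ is minimal. Let $\psi$ be the induced map. Both restrictions in (2) are computed by $W^\sharp\subset V^\sharp$, so they agree.
\end{proof}

\begin{definition}
Let $(V,\Delta)$ be a compact K\"ahler dlt pair, and let $\theta$ trivialize it near two minimal lc centres $W$ and $W'$. A \emph{link} is a bimeromorphic map $\chi\colon W\dashrightarrow W'$ such that $\chi^*\theta_{W'}=\theta_W$ and $\chi^*(\tau|_{W'})=\tau|_W$ for every $\tau\in T(V)_\R$.
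\end{definition}

\begin{proposition}\label{prop:link}
Let $(V,\Delta)$ be a compact K\"ahler dlt pair. Let $\Sigma$ be either $V$ or a connected union of components of $\rddelta$, and let $\theta$ be an $m$-form trivializing the pair near $\Sigma$. Then any two minimal lc centres contained in $\Sigma$ are joined by a link.
\end{proposition}

\begin{proof}
We use induction on $\dim V$. Suppose first that $\Sigma\subset\rddelta$. Minimal centres lying in one component of $\Sigma$ are linked by induction. Two components which meet share a minimal centre. Since $\Sigma$ is connected, we are done.

Now let $\Sigma=V$. By the first case we may assume that $S=\rddelta$ is disconnected. A small $\Q$-factorialization is an isomorphism at the general point of every lc centre, so we may assume that $V$ is $\Q$-factorial. For small rational $\epsilon>0$ the pair $(V,\Delta-\epsilon S)$ is klt, and $K_V+\Delta-\epsilon S\equiv-\epsilon S$ is not pseudoeffective. Theorem \ref{thm:mmp} gives a bimeromorphic contraction $V\dashrightarrow V'$ and a Mori fibre space $u\colon V'\to Z$ on which the transform $S'$ of $S$ is relatively ample.

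The form $\theta$ trivializes $(V',\Delta')$, so this pair is lc and crepant to $(V,\Delta)$. Its non-klt locus is $S'$, because $(V',\Delta'-\epsilon S')$ is klt. The connectedness lemma \cite[Theorem 17.4]{Kol92}, applied on a common resolution, identifies the connected components of $S$ with those of $S'$.

Since $u$ is extremal, some prime component $D_1$ of $S'$ is $u$-ample. Let $D_2$ be any prime component lying in another connected component of $S'$. It is disjoint from $D_1$, so it contains no contracted curve and is finite over $Z$. Hence $\dim Z=\dim V-1$, the general fibre is $\mathbb P^1$, and $D_2$ is horizontal. As $\Delta'$ has degree $2$ on the general fibre, $D_1$ and $D_2$ are its only horizontal components, and both have degree one over $Z$. It follows that $S$ has exactly two connected components. They contain the strict transforms $S_1$ and $S_2$ of $D_1$ and $D_2$, and $u$ induces a bimeromorphic map $\phi\colon S_1\dashrightarrow S_2$.

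Over a neighbourhood of a general point of $Z$ we have $\theta=(dx/x)^{\otimes m}\otimes u^*\theta_Z$, where $D_1=\{x=0\}$ and $D_2=\{x=\infty\}$. Since $m$ is even, $\phi^*\theta_{S_2}=\theta_{S_1}$.

Let $\widetilde V$ be a common K\"ahler resolution of $V$ and $V'$. Let $i_1,i_2\colon\widetilde S\to\widetilde V$ be the maps from a smooth K\"ahler model of the graph of $\phi$ onto the strict transforms of $S_1$ and $S_2$. A holomorphic $2$-form on a $\mathbb P^1$-bundle comes from the base, so $i_1^*-i_2^*$ vanishes on $H^{2,0}(\widetilde V)$. The image of this morphism of rational Hodge structures therefore lies in $\NS(\widetilde S)_\Q$. This means that $\phi^*(\tau|_{S_2})=\tau|_{S_1}$ for all $\tau\in T(V)_\R$.

Now Lemma \ref{lem:compare}, applied to $\phi$, gives a link between a minimal centre in $S_1$ and one in $S_2$. Together with the first case this finishes the proof.
\end{proof}

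\begin{corollary}\label{cor:volume}
Let $\theta$ be an $m$-form trivializing a compact K\"ahler dlt pair, and let $W$ be a minimal lc centre. The number $I(\theta)=\int_W|\theta_W|^{2/m}$ depends neither on $W$ nor on the compact K\"ahler dlt model trivialized by $\theta$.
\end{corollary}

\begin{proof}
Combine Proposition \ref{prop:link} with Lemma \ref{lem:compare}(2).
\end{proof}

\begin{theorem}\label{thm:dlt}
Let $(Y,\Gamma)$ be a compact K\"ahler dlt pair of dimension at most $n$, and let $\eta$ be an $m$-form on $Y$. Let $g$ be a bimeromorphic self-map with $g^*\eta=\lambda\eta$, $\lambda\in\C^*$, which fixes a positive class $\tau$. Assume one of the following:
\begin{enumerate}
\item $\eta$ trivializes $(Y,\Gamma)$.
\item There are a morphism $f\colon Y\to C$ with connected fibres onto a smooth curve and a point $p\in C$ such that $f^{-1}(p)\subset\lfloor\Gamma\rfloor$, the form $\eta$ trivializes $(Y,\Gamma)$ near $f^{-1}(p)$, and $g$ covers an automorphism of $C$ fixing $p$.
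\end{enumerate}
Then $\lambda^N=1$, where $N=N(n,m)$ is as in Theorem \ref{thm:klt}.
\end{theorem}

\begin{proof}
Let $\Sigma=Y$ in case (1) and $\Sigma=f^{-1}(p)$ in case (2). Choose a minimal lc centre $W\subset\Sigma$. Lemma \ref{lem:compare}, applied to $g$, gives a minimal centre $W'\subset\Sigma$ and $\psi\colon W\dashrightarrow W'$ with $\psi^*\eta_{W'}=\lambda\eta_W$ and $\psi^*(\tau|_{W'})=\tau|_W$. Compose $\psi$ with a link from $W'$ to $W$. The resulting self-map of the klt pair $(W,\Gamma_W)$ multiplies $\eta_W$ by $\lambda$ and fixes the positive class $\tau|_W$. Now apply Theorem \ref{thm:klt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Apply Theorem \ref{thm:dlt}(1) to a dlt modification and to the square of a trivializing $m$-form.
\end{proof}

\section{Index of numerically trivial slc pairs}\label{sec:index}

We now prove Theorem \ref{thm:index}. The graph in Step 3 is the one used in \cite[Section 7]{Das26a} and \cite{OAI26c}.

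\begin{proof}[Proof of Theorem \ref{thm:index}]
We may assume that $X$ is connected and that $1\in\Phi$. Let $(V_i,\Delta_i)$ be $\Q$-factorial dlt modifications of the components of the normalization, with the conductor included in the boundary. By Theorem \ref{thm:mmp}, $K_{V_i}+\Delta_i\sim_\Q0$. Fix a K\"ahler class $\omega\in H^2(X,\R)$. Its pullback to a resolution of $V_i$ is nef and big, so it defines a positive class $\tau_i\in T(V_i)_\R$.

\textbf{Step 1:} \emph{The coefficients lie in a finite set.}
Let $D$ be a component of $\Delta_i$, and apply Theorem \ref{thm:mmp} to $(V_i,\Delta_i-\epsilon D)$. We reach a Mori fibre space on which the transform of $D$ is relatively ample. The transform of $(V_i,\Delta_i)$ is crepant to it, and so is lc. The general fibre is thus a projective lc pair with numerically trivial log canonical divisor, and the coefficient of $D$ occurs in its boundary. By the global ACC \cite[Theorem 1.5]{HMX14}, this coefficient belongs to a finite set depending only on $n$ and $\Phi$. Choose an even $m_0=m_0(n,\Phi)$ such that every $m_0\Delta_i$ is integral.

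\textbf{Step 2:} \emph{The components have bounded index.}
Let $k$ be the order of the divisorial sheaf $\mathcal O_{V_i}(m_0(K_{V_i}+\Delta_i))$. The associated cyclic cover is connected and quasi-\'etale of degree $k$. The pair induced on it is K\"ahler and lc, and is trivialized by an $m_0$-form. A generator of the Galois group multiplies this form by a primitive $k$-th root of unity, and fixes the pullback of $\tau_i$. By Theorem \ref{thm:char}, $k$ is bounded in terms of $n$ and $m_0$. Hence there is an even $m_1=m_1(n,\Phi)$ such that each $(V_i,\Delta_i)$ is trivialized by an $m_1$-form $\theta_i$.

\textbf{Step 3:} \emph{The gluing scalars.}
Let $S\subset V_i$ be the strict transform of a component of the conductor. The Galois involution gives a bimeromorphic map $\iota\colon S\dashrightarrow S'$ over $X$, where $S'\subset V_j$ is another such divisor. We allow $j=i$ and $S'=S$. We claim that
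\begin{equation}\label{eq:edge}
\iota^*(\theta_j)_{S'}=c_S\,(\theta_i)_S\quad\text{for some }c_S\in\C^*,\qquad \iota^*(\tau_j|_{S'})=\tau_i|_S.
\end{equation}
The second equality holds because both sides are pulled back from $\omega$. For the first, choose $r$ such that $rm_1(K_X+\Delta)$ is Cartier. A local generator of this line bundle has $\iota$-invariant residues. On the normalization it differs from $\theta_i^r$ and $\theta_j^r$ by units. So $c_S^r$ is a nowhere vanishing holomorphic function on the normalization of a compact conductor component, and is constant.

Form the graph with vertices $V_i$ and with an oriented edge from $V_i$ to $V_j$ for each $S$ as above. The opposite edge is given by $S'$, and $c_{S'}=c_S^{-1}$.

\textbf{Step 4:} \emph{Closed walks.}
Fix a minimal lc centre $W_i$ in each $V_i$, and consider an edge $S$ from $V_i$ to $V_j$. Apply Lemma \ref{lem:compare} to $\iota$, and compose the result with links in $V_i$ and $V_j$ from Proposition \ref{prop:link}. By \eqref{eq:edge} we obtain a bimeromorphic map $\psi_S\colon W_i\dashrightarrow W_j$ with
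\[\psi_S^*(\theta_j)_{W_j}=c_S\,(\theta_i)_{W_i},\qquad\psi_S^*(\tau_j|_{W_j})=\tau_i|_{W_i}.\]
The composition of these maps along a closed walk is a self-map of some $W_i$. It fixes the positive class $\tau_i|_{W_i}$, and it multiplies $(\theta_i)_{W_i}$ by the product of the scalars $c_S$ along the walk. By Theorem \ref{thm:klt}, the $N$-th power of this product is $1$, where $N=N(n,m_1)$. This integer does not depend on the length of the walk.

\textbf{Step 5:} \emph{Descent.}
Put $m=Nm_1$. Rescale the forms $\theta_i^N$ so that their residues match along the edges of a spanning tree. By Step 4 they then match along every edge. Outside an analytic subset of codimension two, $X$ is smooth or has double normal crossings disjoint from $\Supp\Delta$. On this open set the rescaled forms define a nowhere vanishing section of $\omega_X^{[m]}(m\Delta)$; compare \cite[Proposition 5.8]{Kol13}. This sheaf and $\mathcal O_X$ are both $S_2$, so they are isomorphic on $X$.
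\end{proof}

\begin{remark}
Apart from the K\"ahler property of the normalization, we used only a class in $H^2(X,\R)$ whose pullback to a resolution of each component is a big $(1,1)$-class. Some such assumption is needed. The threefold of \cite[Theorem 1.5]{Das26a} has K\"ahler normalization, and its canonical bundle is numerically trivial of infinite order.
\end{remark}

\section{Effective Iitaka fibrations}\label{sec:iitaka}

In this section we show that the moduli part in the canonical bundle formula is nef and has bounded denominators. We then prove Theorem \ref{thm:iitaka} and Corollary \ref{cor:main}.

Let $(X,\Delta)$ be a compact K\"ahler dlt pair of dimension $n$ with coefficients in $\Phi$. Let $f\colon X\to Z$ be a morphism with connected fibres onto a normal projective variety of positive dimension. Assume that $K_X+\Delta$ is $\Q$-linearly equivalent to the pullback of a $\Q$-Cartier divisor. Fix an even $m$ for which Theorem \ref{thm:index} holds in all dimensions at most $n$, and let $N=N(n,m)$ be as in Theorem \ref{thm:klt}.

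By Theorem \ref{thm:index} for the general fibre, the sheaf $f_*\mathcal O_X(\lfloor m(K_X+\Delta)\rfloor)$ has rank one. Since $Z$ is projective, it has a nonzero rational section. This is an $m$-form $\Theta$ on $X$ such that $\frac1m\Div\Theta+\Delta$ is vertical. A meromorphic function with vertical divisor is constant on the general fibre, and so comes from $Z$. Therefore
\begin{equation}\label{eq:D}
\tfrac1m\Div\Theta+\Delta=f^*D
\end{equation}
for a $\Q$-Cartier divisor $D$ on $Z$. For every positive multiple $l$ of $m$, the map $h\mapsto h\,\Theta^{l/m}$ gives
\begin{equation}\label{eq:sections}
H^0(Z,\lfloor lD\rfloor)\cong H^0(X,\lfloor l(K_X+\Delta)\rfloor).
\end{equation}

Fix a rational top form $\nu\neq0$ on $Z$ and write $\Theta=\theta\otimes f^*\nu^{\otimes m}$. For general $z\in Z$, the form $\theta_z$ trivializes the dlt fibre $(X_z,\Delta_z)$. Put $I(z)=I(\theta_z)$, as in Corollary \ref{cor:volume}.

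Let $\pi\colon Z'\to Z$ be a projective resolution. For a prime divisor $P\subset Z'$, let $t_P$ be the log canonical threshold of the pullback of $P$ over the general point of $P$, with respect to the crepant pullback of $(X,\Delta)$. As usual, put
\[K_{Z'}=\Div\nu,\qquad B_{Z'}=\sum_P(1-t_P)P,\qquad M_{Z'}=\pi^*D-K_{Z'}-B_{Z'}.\]

\begin{proposition}\label{prop:denominator}
Let $P\subset Z'$ be a prime divisor and $\mu=\mult_PM_{Z'}$. Let $C\subset Z'$ be a general complete intersection curve of very ample divisors, let $p\in C\cap P$, and let $t$ be a rational function on $C$ with a simple zero at $p$. Then:
\begin{enumerate}
\item $Nm\mu\in\Z$.
\item The function $|t|^{2(\epsilon-\mu)-2}\,I$ is integrable near $p$ on $C$ if and only if $\epsilon>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{Restriction and base change.}
Take a K\"ahler log resolution $X'$ of $(X,\Delta)$ which maps to $Z'$, and on which $\Div\Theta$ and the preimage of $P$ together have simple normal crossing support. Let $E$ be a component of that preimage which dominates $P$, and let $b_E$ be its multiplicity. By \eqref{eq:D},
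\[a(E,\Theta)=a(E,X,\Delta)+b_E\mult_P\pi^*D,\qquad t_P=\min_E\frac{a(E,X,\Delta)}{b_E}.\]
The preimage $X_C\subset X'$ of $C$ is a compact K\"ahler manifold, on which these divisors still have normal crossings. For the $m$-form $\theta^\flat=\theta\otimes(dt/t)^{\otimes m}$ on $X_C$ we get
\[\min_E\frac{a(E,\theta^\flat)}{\ord_Et}=t_P+\mult_P\pi^*D-\ord_P\nu-1=\mu,\]
where $E$ now runs over the components of the fibre over $p$. So the divisor $-\frac1m\Div\theta^\flat+\mu\Div t$ defines a sub-lc pair near that fibre, and some component of the fibre has coefficient one.

Let $k$ be the denominator of $m\mu$. Let $C'\to C$ be the cyclic cover $s^k=t$, and let $p'$ be the unique point over $p$. On the normalization of $X_C\times_CC'$ consider the $m$-form
\[\eta=s^{-km\mu}\,\theta\otimes(ds/s)^{\otimes m}.\]
By the ramification formula \cite[Proposition 5.20]{KM98}, the divisor $-\frac1m\Div\eta$ also defines a sub-lc pair near the fibre over $p'$, and some component of that fibre has coefficient one. A generator $g$ of the Galois group multiplies $\eta$ by a primitive $k$-th root of unity, because $km\mu$ is prime to $k$. Moreover, $g$ fixes the positive class obtained by pulling back a K\"ahler class from $X_C$.

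\textbf{Step 2:} \emph{A dlt model.}
Let $f_0\colon Y_0\to C'$ be a K\"ahler log resolution of this base change. Let $\Gamma_0$ be the sum of three divisors: the positive horizontal part of $-\frac1m\Div\eta$, the reduced fibre over $p'$, and a large number of general fibres. Then $(Y_0,\Gamma_0)$ is dlt, and
\[G_0=\tfrac1m\Div\eta+\Gamma_0\sim_\Q K_{Y_0}+\Gamma_0.\]
The divisor $G_0$ is effective near $f_0^{-1}(p')$ and omits a component of this fibre. On a general fibre it is effective and exceptional over the corresponding fibre of $f$. Hence, with enough general fibres in $\Gamma_0$, the divisor $K_{Y_0}+\Gamma_0$ has Iitaka dimension one and $f_0$ is its Iitaka fibration.

Theorem \ref{thm:mmp} gives a bimeromorphic contraction to a compact K\"ahler dlt pair $(Y,\Gamma)$ with $K_Y+\Gamma$ semiample. Its semiample fibration is a morphism $f_Y\colon Y\to C'$. The transform $G$ of $G_0$ is $\Q$-linearly trivial over $C'$ and has effective horizontal part. So it is the pullback of a $\Q$-divisor on $C'$, whose coefficient $c$ at $p'$ is nonnegative. The comparison formula in Theorem \ref{thm:mmp} gives $G_0\geq c\,f_0^*p'$ near the fibre, so $c=0$.

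Thus $\eta$ trivializes $(Y,\Gamma)$ near $f_Y^{-1}(p')$. This fibre lies in $\lfloor\Gamma\rfloor$, since no divisor was extracted. By Theorem \ref{thm:dlt}(2), $k$ divides $N$. This proves (1).

\textbf{Step 3:} \emph{The integral.}
Let $W$ be minimal among the lc centres of $(Y,\Gamma)$ which dominate $C'$. Over a small disc around $p'$, all proper lc centres of $(W,\Gamma_W)$ lie over $p'$. There is at least one, because $W$ meets $f_Y^{-1}(p')\subset\lfloor\Gamma\rfloor$. Hence $|t|^{2\epsilon}|\eta_W|^{2/m}$ is integrable over this disc exactly when $\epsilon>0$.

The components of a general fibre of $W\to C'$ are minimal lc centres of the fibre of $Y$. By Corollary \ref{cor:volume}, the integral of $|\eta_W|^{2/m}$ along the fibres is a constant multiple of $|t|^{-2\mu}\,I\,|ds/s|^2$. Now (2) follows from Fubini's theorem.
\end{proof}

The next statement is well known for projective morphisms. As in \cite{FG14}, we prove it by passing to a minimal horizontal lc centre.

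\begin{proposition}\label{prop:nef}
There is a projective resolution $\pi\colon Z'\to Z$ such that $M_{Z'}$ is nef and the union of $\Supp B_{Z'}$ and the exceptional divisors has simple normal crossings.
\end{proposition}

\begin{proof}
Let $W$ be minimal among the lc centres of $(X,\Delta)$ which dominate $Z$. Its general fibre $W_z$ is a disjoint union of, say, $q$ minimal lc centres of $(X_z,\Delta_z)$, of dimension $d$. Let $\widehat W$ be an equivariant K\"ahler resolution of the cyclic cover of degree $m$ obtained by taking an $m$-th root of the residue $\Theta_W$. It may be disconnected.

Over a small smooth Zariski open set $Z^\circ\subset Z$, the groups $H^d(\widehat W_z,\R)$ form a variation of Hodge structure. A K\"ahler class on $\widehat W$ polarizes it over $\R$. Let $\mathcal E$ be the eigenbundle of $H^{d,0}$ which contains the root of the residue of $\theta$. On a component of $W_z$, an element of $\mathcal E_z$ is this root times a meromorphic function. Square integrability and the effectivity of $\Delta_{W_z}$ show that the function has no poles, so it is constant. Hence $\mathcal E$ has rank $q$.

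After shrinking $Z^\circ$, the roots on the $q$ components form local orthogonal frames of $\mathcal E$. By Corollary \ref{cor:volume}, each has squared Hodge norm a fixed constant times $I$. The $m$-th power of their exterior product is a single-valued nowhere vanishing section $\xi$ of $(\det\mathcal E)^{\otimes m}$, with
\begin{equation}\label{eq:norm}
\|\xi\|^2=\text{const}\cdot I^{mq}.
\end{equation}

Shrink $Z^\circ$ further and choose $Z'$ so that $Z'\setminus Z^\circ$ is a simple normal crossing divisor containing the exceptional divisors and the supports of $\pi^*D$, $K_{Z'}$ and $B_{Z'}$. The local monodromies are quasi-unipotent. On a Kawamata cover $\rho\colon Z''\to Z'$ they become unipotent, and the canonical extension of $H^{d,0}$ is nef. This is the semipositivity theorem of \cite{Kaw81}; for real polarizations see \cite{FF19}. Its direct summand $\overline{\mathcal E}$ is nef, and so is $L=(\det\overline{\mathcal E})^{\otimes m}$.

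Near a general point of a boundary component of $Z''$, write $\xi=h\,e$ with $e$ a local frame of $L$. Along a transverse disc with coordinate $w$, both $\|e\|$ and $\|e\|^{-1}$ are bounded by a power of $-\log|w|$ \cite{Sch73}. We use the discs lying over general complete intersection curves, which fill a neighbourhood of the point. By \eqref{eq:norm} and Proposition \ref{prop:denominator}(2), the function $h$ is meromorphic on each of these discs, and its order is the coefficient of the boundary component in $mq\,\rho^*M_{Z'}$. So $\xi$ is a meromorphic section of $L$ with divisor $mq\,\rho^*M_{Z'}$. Hence $M_{Z'}$ is nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iitaka}]
We may assume that $1\in\Phi$. The comparison formula in Theorem \ref{thm:mmp} shows that passing to a good minimal model does not change the spaces $H^0(X,\lfloor l(K_X+\Delta)\rfloor)$. So we may assume that $(X,\Delta)$ is dlt and that $K_X+\Delta$ is semiample, with fibration $f\colon X\to Z$. If $Z$ is a point, we apply Theorem \ref{thm:index}. Otherwise we are in the setting of this section, and $D$ is ample.

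Take $Z'$ from Proposition \ref{prop:nef}. By Proposition \ref{prop:denominator}, $NmM_{Z'}$ is a nef Cartier divisor. Let $B'$ be obtained from $B_{Z'}$ by giving every $\pi$-exceptional divisor the coefficient one. For a non-exceptional $P$, the number $t_P\in[0,1]$ is a local log canonical threshold of a Cartier divisor with respect to $(X,\Delta)$. By the ACC for log canonical thresholds on analytic spaces \cite{HMX14,Fuj22b}, the coefficients of $B'$ lie in a DCC set depending only on $n$ and $\Phi$. Since $t_P\geq0$ for all $P$,
\[K_{Z'}+B'+M_{Z'}=\pi^*D+E,\]
where $E$ is effective and $\pi$-exceptional. In particular this divisor is big.

By Theorem \ref{thm:BZ} there is a multiple $l$ of $m$, depending only on $n$ and $\Phi$, such that $|\lfloor l(\pi^*D+E)\rfloor|$ is birational. Its sections are those of $\lfloor lD\rfloor$. By \eqref{eq:sections}, the map defined by $|\lfloor l(K_X+\Delta)\rfloor|$ is $f$ followed by a birational map.
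\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A uniruled manifold has no nonzero pluricanonical forms. If $X$ is not uniruled, then $K_X$ is pseudoeffective by \cite{Ou25}, and Theorem \ref{thm:iitaka} gives $H^0(X,lK_X)\neq0$. This proves (1).

The Iitaka volume is the limit of $\kappa!\,h^0(X,l(K_X+\Delta))/l^\kappa$ over sufficiently divisible $l$, where $\kappa=\dim Z$. It equals $1$ if $\kappa=0$. Otherwise, by \eqref{eq:sections}, it is the volume of $K_{Z'}+B'+M_{Z'}$. So (2) follows from Theorem \ref{thm:BZ}.
\end{proof}

\begin{remark}
Theorem \ref{thm:iitaka} cannot be strengthened to uniform base point freeness on minimal models. If a minimal elliptic surface has a smooth multiple fibre of multiplicity $k$, then $K_X$ restricts to a line bundle of order $k$ on the reduced fibre. So $|lK_X|$ has base points unless $k$ divides $l$.
\end{remark}

\end{document}
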